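\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{\mathcal O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\SK}{\mathrm{SK}}
\newcommand{\DE}{\mathrm{DE}}
\newcommand{\algline}{\par\noindent\rule[0.5ex]{\columnwidth}{1pt}\par\noindent}

\title{Optimal Matrix--Vector Complexity of Spectral Composite\\ Optimization and Semidefinite Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
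\maketitle

\begin{abstract}
This paper determines, up to logarithmic factors, how many matrix--vector products are needed to minimize a convex composite function over the positive semidefinite matrices of unit trace. It presents a randomized method that keeps the accelerated rate of methods based on full spectral decompositions, while its amortized cost per iteration is that of a polylogarithmic number of Lanczos runs. For semidefinite programs with constraint matrices of norm at most one, the method finds an explicit $\eps$-optimal primal--dual pair with $\tO(\eps^{-3/2})$ products, in time nearly linear in the number of nonzeros. The best previous bound known to us with only logarithmic dependence on the dimensions is $\tO(\eps^{-5/2})$. For smooth objectives the method uses $\tO(\eps^{-1})$ products, against $\tO(\eps^{-3/2})$ for the Frank--Wolfe method. Matching lower bounds are proved for all randomized algorithms that output a primal solution. The method also serves as an inner solver for matrix completion with nonconvex spectral regularizers.
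\end{abstract}

\section{Introduction}\label{sec:intro}

Many matrix problems in control, signal processing and statistics take the form
\begin{equation}\label{eq:P}
\phi_*:=\min_{X\in\cS}\big\{\phi(X):=\ip CX+g(\cA(X))\big\},\qquad \cS:=\{X\in\R^{n\times n}:X\succeq0,\ \tr X=1\},
\end{equation}
where $\cA(X)=(\ip{A_i}X)_{i=1}^m$, the matrices $C,A_1,\dots,A_m$ are symmetric, and $g$ is convex. We are interested in instances where $n$ is too large for a spectral decomposition but the data can be applied to a vector cheaply. Three examples follow.
\begin{itemize}
\item \textit{Semidefinite Programming.} If $C=0$ and $g(v)=\max_iv_i$, then \eqref{eq:P} is the feasibility form of a semidefinite program (SDP) with bounded trace. Its dual maximizes $\lambda_{\min}(\sum_iy_iA_i)$ over the unit simplex.
\item \textit{Matrix Completion and Phase Retrieval.} Least squares over a nuclear norm ball, or over positive semidefinite matrices of bounded trace, is an instance with quadratic $g$.
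\item \textit{Nonconvex Spectral Regularization.} The log-sum, MCP and SCAD penalties on singular values are sums of a multiple of the nuclear norm and a smooth concave spectral function \cite{YK}. Linearizing the concave part gives an instance of \eqref{eq:P}.
\end{itemize}

Composite gradient methods solve such problems with one full spectral decomposition per iteration. Kong and Monteiro \cite{KM} take this decomposition to be the dominant cost of spectral composite optimization, and design inexact methods that call for it less often. Methods that avoid it altogether, such as the Frank--Wolfe method, use one Lanczos run per iteration but need about the square of the accelerated iteration count.

Our goal is to find the true cost of \eqref{eq:P} when the unit of work is a matrix--vector product. We show that the accelerated iteration count and the cost of a Lanczos run per iteration can be had together, and that nothing better is possible.

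\medskip
\emph{Motivation of our approach.} Consider the SDP case. Entropic smoothing solves it in $\tO(1/\eps)$ iterations, each of which evaluates $\cA(X)$ at a matrix $X$ proportional to $e^{-H/\eps}$ with $\|H\|\le1$. Applying $X^{1/2}$ to one vector, up to scale, costs $\tO(\eps^{-1/2})$ products. Plain random sampling needs $\eps^{-2}$ such vectors over the whole run, which explains the exponent $5/2$. Three observations reduce this number to $\tO(1/\eps)$.
\begin{itemize}
\item[(i)] With $k$ vectors, the difference $\cA(X)-\cA(X')$ can be estimated with error $\tO(\|X^{1/2}-X'^{1/2}\|_F/k)$.
\item[(ii)] An extragradient method can be damped at all dyadic time scales at once, at only a logarithmic cost. The squared movement at each scale then has a small sum. A difference across $2^j$ iterations therefore needs only $\tO(2^j)$ vectors, and it is needed only once every $2^j$ iterations.
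\item[(iii)] If the sampling errors between restarts are kept, the last iterate converges linearly to the exact solution of a slightly shifted problem. One more sketch turns it into an explicit low-rank matrix.
\end{itemize}

\emph{Contributions and main results.} Let $g$ be $L$-smooth, let $\Lambda$ measure the size of the $A_i$, and let $G$ bound the operator norm of the gradient of $\phi$. These constants are defined in Subsection~\ref{subsec:prb}. Theorem~\ref{thm:upper} shows that an $\eps$-optimal solution of rank $\tO(\Lambda\sqrt{L/\eps})$, together with a dual certificate, can be found with
\[
\tO\big(\Lambda\sqrt{LG}/\eps\big)
\]
products. Corollary~\ref{cor:sdp} deduces that SDPs with $\|A_i\|\le1$ can be solved with $\tO(\eps^{-3/2})$ products and $\tO((\mathrm{nnz}+n+m)\eps^{-3/2})$ arithmetic operations, where $\mathrm{nnz}$ is the number of nonzeros in the data. Theorem~\ref{thm:lower} shows that both product counts are optimal up to logarithmic factors, even for randomized algorithms that know all data matrices but one.

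The lower bounds concern explicit primal solutions, and say nothing about computing only the optimal value. The consequence for nonconvex regularizers (Corollary~\ref{cor:mc}) is an upper bound that is not claimed to be optimal. We work in exact arithmetic, do not optimize logarithmic factors, and report no experiments.

\medskip
\emph{Related works.} Smoothing \cite{Nes} and mirror-prox \cite{Nem} solve the SDP with $\tO(1/\eps)$ full decompositions. Randomized sketches replace these by products in \cite{AK,BBN,AL,CDST}. The best bound known to us in this line is the $\tO(\eps^{-5/2})$ of Carmon, Duchi, Sidford and Tian \cite{CDST}; see \cite{YTFUC} for a storage-efficient method. The rates in \cite{dAEK,GH} depend polynomially on the dimensions. For smooth $g$, the Frank--Wolfe method \cite{Haz,JS} needs $\tO(L\Lambda^2G^{1/2}\eps^{-3/2})$ products. In that bound, $\Lambda$ may be replaced by the norm of $\cA$ on $\cS$, which can be smaller. Methods based on low-rank proximal steps \cite{AHHL,Gar} assume a low-rank solution and a growth condition, which we do not.

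Several ingredients are borrowed. Deflation before sampling is the idea of Hutch++ \cite{MMMW}, and a related compression of density matrices appears in \cite{HRS}. Estimating differences of traces, also along a binary tree, is due to \cite{DM,WZZ}. Recursive gradient estimates come from \cite{SARAH}, and the removal of bias from \cite{RG}. Extragradient methods with a single anchor appear in \cite{CJST,AM}, and the primal--dual view of acceleration that we use is that of \cite{LZ,CST}. To our knowledge, the damping at all scales and the shifted comparison point in (iii) are new.

Lower bounds for products are known for eigenvectors \cite{SER}, linear systems \cite{DEM} and matrix games \cite{WF}. Ours rests on a self-contained direct-sum bound for several linear systems with the same matrix.

\medskip
\emph{Organization of the paper.} Section~\ref{sec:back} collects background facts. Section~\ref{sec:method} states the methods and the main theorems. Section~\ref{sec:sketch} constructs the estimators that the methods call, and Section~\ref{sec:apps} gives the applications. Sections~\ref{sec:upper} and \ref{sec:lower} prove the upper and lower bounds. Appendix~\ref{app:tools} states the published results that are used.

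\subsection{Notation and Basic Definitions}

The symbol $\|\cdot\|$ is the Euclidean norm of a vector and the operator norm of a matrix. The Frobenius and nuclear norms are $\|\cdot\|_F$ and $\|\cdot\|_*$, and $\|\cdot\|_p$ is the $\ell_p$ norm. A Gaussian matrix has independent $N(0,1)$ entries. For a differentiable function $f$, we set $D_f(x,x'):=f(x)-f(x')-\ip{\nabla f(x')}{x-x'}$. We write $\cA^*u:=\sum_iu_iA_i$ and $H(u):=C+\cA^*u$. The relation $a\lesssim b$ means that $a\le cb$ for an absolute constant $c$. The notation $\tO$ hides powers of the logarithms of $n$, $m$, $G/\eps$ and $L\Lambda^2/\eps$.

A \emph{product} is the computation of $H(u)x$ for given $u\in\R^m$ and $x\in\R^n$. An \emph{evaluation} is the computation of $\cA(xx^T)$. Our method accesses the matrices in no other way.

\section{Background Material}\label{sec:back}

This section records the assumptions and some properties of entropic smoothing. We fix $2\le p\le\max\{2,\log m\}$, let $1/p+1/q=1$, and assume that there are known $L,\Lambda,G>0$ such that:
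\begin{itemize}
\item[(A1)] $g:\R^m\to\R$ is convex and $\|\nabla g(v)-\nabla g(v')\|_q\le L\|v-v'\|_p$ for all $v,v'$;
\item[(A2)] $\|(\|A_1x\|,\dots,\|A_mx\|)\|_p\le\Lambda\|x\|$ for all $x\in\R^n$;
\item[(A3)] $\nabla g(v)\in\cU:=\{u:\|H(u)\|\le G\}$ for all $v\in\R^m$.
\end{itemize}
For $\mu>0$, define
\[
F(u):=\mu\log\tr e^{-H(u)/\mu},\qquad X(u):=\frac{e^{-H(u)/\mu}}{\tr e^{-H(u)/\mu}},\qquad h(u,u'):=\|X(u)^{1/2}-X(u')^{1/2}\|_F .
\]
Note that $h$ obeys the triangle inequality and $h^2\le2$.

\begin{lem}\label{lem:basic}
The following statements hold.
\begin{itemize}
\item[(a)] For symmetric $B$ and any $R$, we have $\|\cA(B)\|_p\le\Lambda\|B\|_*$, $\|\cA^*u\|\le\Lambda\|u\|_q$ and $\|(\|A_iR\|_F)_i\|_p\le\Lambda\|R\|_F$.
\item[(b)] If $S,S'$ are symmetric with unit Frobenius norm, then $\|S^2-S'^2\|_*\le2\|S-S'\|_F$.
\item[(c)] $\nabla F(u)=-\cA(X(u))$ and $\mu h(u,u')^2\le D_F(u,u')\le\Lambda^2\|u-u'\|_q^2/(2\mu)$.
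\item[(d)] $\|\nabla g(v)-\nabla g(v')\|_q^2/(2L)\le D_g(v,v')\le L\|v-v'\|_p^2/2$.
\item[(e)] $\ip{H(u)}{X(u)}\le\lambda_{\min}(H(u))+\mu\log n$.
\item[(f)] For each $\xi\in\R^m$ there is a pair $z^*(\xi)=(u^*,v^*)$, continuous in $\xi$, with
\begin{equation}\label{eq:fixed}
u^*=\nabla g(v^*),\qquad v^*=\cA(X(u^*))+\xi .
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
(a) By (A2), $\|\cA(xx^T)\|_p\le\Lambda\|x\|^2$. This gives the first bound and, by duality, the second. For the third, sum over the columns of $R$ and use the triangle inequality in $\ell_{p/2}$.

(b) Write $S^2-S'^2=(S-S')S+S'(S-S')$.

(c) The gradient formula and the upper bound follow from (a) and \cite{Nes}, where the Hessian of $\log\tr\exp$ in a direction $B$ is shown to be at most $\|B\|^2$. Let $(\alpha_i,x_i)$ and $(\gamma_j,y_j)$ be the eigenpairs of $X(u')$ and $X(u)$. Since $\mu\log X(u)=-H(u)-F(u)I$ and $\log t\ge2-2t^{-1/2}$,
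\[
D_F(u,u')=\mu\sum_{i,j}\ip{x_i}{y_j}^2\alpha_i\log\frac{\alpha_i}{\gamma_j}\ge2\mu\sum_{i,j}\ip{x_i}{y_j}^2\big(\alpha_i-\sqrt{\alpha_i\gamma_j}\big)=\mu h(u,u')^2 .
\]

(d) These are the standard consequences of (A1).

(e) The matrix $X(u)$ minimizes $\ip{H(u)}X+\mu\tr(X\log X)$ over $\cS$, and $-\log n\le\tr(X\log X)\le0$ on $\cS$.

(f) Let $X_\xi$ be the unique minimizer over $\cS$ of $\ip CX+g(\cA(X)+\xi)+\mu\tr(X\log X)$. It is continuous in $\xi$. Set $v^*=\cA(X_\xi)+\xi$ and $u^*=\nabla g(v^*)$. The matrix $X_\xi$ remains a minimizer when $g$ is linearized at $v^*$, so $X_\xi=X(u^*)$.
\end{proof}

\section{Anchored Extragradient Methods}\label{sec:method}

This section has three subsections. The first describes the goal and the subroutines, the second states the methods and their complexity, and the third states the lower bounds. Proofs are postponed to Sections~\ref{sec:upper} and \ref{sec:lower}.

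\subsection{Problem of Interest and Outline of the Methods}\label{subsec:prb}

We consider \eqref{eq:P} under (A1)--(A3), with a tolerance $0<\eps\le G$. For $p=2$, the best constant in (A2) is $\|\sum_iA_i^2\|^{1/2}$. For $p=\max\{2,\log m\}$, one may take $\Lambda=e\max_i\|A_i\|$.

For $v\in\R^m$ and $y=\nabla g(v)$, let $\psi(v):=\lambda_{\min}(H(y))+g(v)-\ip yv$. Then
\begin{equation}\label{eq:gap}
\phi(X)-\psi(v)=\ip{H(y)}X-\lambda_{\min}(H(y))+D_g(\cA(X),v)\ge0\qquad\forall X\in\cS,
\end{equation}
so $\psi(v)\le\phi_*$. We seek a pair $(X,v)$ for which this gap is at most $\eps$.

The methods approximately solve \eqref{eq:fixed} with $\xi=0$, and their iterates are pairs $z=(u,v)\in\cU\times\R^m$. We write $y(z):=\nabla g(v)$. A function of $u$ that is applied to $z$ acts on the first component of $z$. Two randomized subroutines from Section~\ref{sec:sketch} are used, and each call draws fresh randomness:
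\begin{itemize}
\item $\SK(u,k)$ returns a matrix of $\cS$, factored and of rank at most $3k$, whose image under $\cA$ is close to $\cA(X(u))$;
\item $\DE(u,u',k)$ returns an unbiased estimate of $\cA(X(u)-X(u'))$.
\end{itemize}

Let $\sigma$ be as in Proposition~\ref{prop:est}, and let $\mu:=\eps/(c_1\log2n)$ for a large absolute constant $c_1$. Increase $L$, if necessary, so that $\kappa:=\Lambda\sqrt{L/\mu}\ge1$. Set $\eta:=1/(5\kappa)$, let $J$ be the least nonnegative integer with $\eta2^J\ge16(J+3)$, and define
\begin{equation}\label{eq:params}
\begin{gathered}
T:=2^J,\qquad \alpha:=\eta+\sum_{j=0}^J2^{-j},\qquad k:=\lceil16+2\sigma\sqrt p\,\rceil,\\
\Theta:=2+\kappa+G/\mu,\qquad K:=\lceil6\log_2\Theta\rceil,\qquad \beta:=\Theta^{-3},\qquad \bar k:=kTK .
\end{gathered}
\end{equation}

\subsection{Static and Dynamic AEG Methods}

The static anchored extragradient (AEG) method keeps one anchor $a_j$ for each time scale $2^j$. Its input $b$ is an estimate of $\cA(X(z_0))$.

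\algline\textbf{Static AEG Method}\algline
\textbf{Input}: $z_0\in\cU\times\R^m$ and $b\in\R^m$;\quad\textbf{Output}: a point of $\cU\times\R^m$;
\begin{itemize}
\item[0.] set $t=0$ and $a_0=\dots=a_J=z_0$;
\item[1.] for each $j<J$ such that $2^j$ divides $t$, set $\delta_j=\DE(a_j,a_{j+1},2^jk)$; then set $b_t=b+\sum_{j=0}^{J-1}\delta_j$;
\item[2.] compute, in this order,
\begin{align*}
w_t&=\frac1\alpha\Big[\eta\,\big(y(z_t),\,b_t\big)+\sum_{j=0}^J2^{-j}a_j\Big],\qquad \delta=\DE(w_t,z_t,k),\\
z_{t+1}&=\frac1\alpha\Big[\eta\,\big(y(w_t),\,b_t+\delta\big)+\sum_{j=0}^J2^{-j}a_j\Big];
\end{align*}
\item[3.] update $t\gets t+1$; for each $j\le J$ such that $2^j$ divides $t$, replace $a_j$ by the mean of $z_{t-2^j+1},\dots,z_t$; if $t=T$, \textbf{output} $a_J$; otherwise, go to step 1.
\end{itemize}
\algline

We make three remarks. First, during iteration $t$ we have $a_0=z_t$ and $a_J=z_0$, so $b_t$ is a telescoping estimate of $\cA(X(z_t))$. Second, all updates are convex combinations, so by (A3) all first components stay in $\cU$. Third, every time scale uses the same total sample size $kT$.

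The dynamic method restarts the static one. It updates its estimate by differences and never recomputes it from scratch.

\algline\textbf{Dynamic AEG Method}\algline
\textbf{Input}: the data of (A1)--(A3) and $\eps$;\quad\textbf{Output}: a pair $(\hat X,\hat v)\in\cS\times\R^m$;
\begin{itemize}
\item[0.] set $z^0=(\nabla g(0),0)$ and $b^0=\cA(\SK(z^0,\bar k))$;
\item[1.] for $\ell=0,\dots,K-1$, let $z^{\ell+1}$ be the output of the static method on $(z^\ell,b^\ell)$, and set $b^{\ell+1}=b^\ell+\DE(z^{\ell+1},z^\ell,\bar k)$;
\item[2.] \textbf{output} $\hat X=\SK(z^K,\bar k)$ and $\hat v=b^K$.
\end{itemize}
\algline

\begin{thm}\label{thm:upper}
Let $\bar\kappa:=1+\Lambda\sqrt{L/\eps}$. The following statements hold about the dynamic AEG method:
\begin{itemize}
\item[(a)] $\E[\phi(\hat X)-\psi(\hat v)]\le\eps$, and $\hat X=\hat Y\hat Y^T$ for an explicit matrix $\hat Y$ with $\tO(\bar\kappa)$ columns;
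\item[(b)] in expectation, it uses $\tO(\bar\kappa\sqrt{G/\eps})$ products, $\tO(\bar\kappa)$ evaluations and $\tO(\bar\kappa)$ gradients of $g$;
\item[(c)] in expectation, its remaining work is $\tO(n\bar\kappa\sqrt{G/\eps}+m\bar\kappa+n\bar\kappa^{1.4})$ arithmetic operations.
\end{itemize}
\end{thm}

The last term in (c) relies on fast matrix multiplication, while (a) and (b) do not. The value $\phi(\hat X)$ can be computed from $\hat Y$. By Markov's inequality, the best of $\mathcal O(\log(1/\nu))$ independent runs is therefore $2\eps$-optimal with probability at least $1-\nu$.

\subsection{Lower Complexity Bounds}

In the next result, an algorithm is given all the data except one matrix, which it may multiply by adaptively chosen vectors. It may randomize and compute without limit, and it must output a matrix $X\in\cS$, of any rank. A product or an evaluation costs at most one such multiplication.

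\begin{thm}\label{thm:lower}
There is an absolute constant $c>0$ with the following properties. Consider an algorithm that outputs an $\eps$-optimal $X$ with probability at least $1/2$ on every instance of the class in question.
\begin{itemize}
\item[(a)] For the class $\min_{X\in\cS}\max_i\ip{A_i}X$ with $\|A_i\|\le1$ and $A_1$ hidden, and for $\eps\le c$, it needs at least $c\,\eps^{-3/2}$ multiplications in the worst case.
\item[(b)] For the class \eqref{eq:P} under (A1)--(A3) with $p=2$ and $C$ hidden, and for $\eps\le c\min\{L\Lambda^2,G\}$, it needs at least $c\,\Lambda\sqrt{LG}/\eps$ multiplications in the worst case.
\end{itemize}
In both cases, the dimensions $n$ and $m$ of the hard instances are polynomial in the stated bound.
\end{thm}

\section{Exploiting the Spectral Structure}\label{sec:sketch}

This section constructs $\SK$ and $\DE$. The first subsection states them together with their properties, and the second proves those properties. Here $k\ge16$ is an arbitrary integer and $\beta\in(0,1]$.

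\subsection{Spectral Sketching Procedure}

The procedure below compresses two matrices $X(u)$ and $X(u')$ with one shared sketch. It does not need their normalizing constants.

\algline\textbf{Sketching Procedure}\algline
\textbf{Input}: $u,u'\in\cU$ and $k$;\quad\textbf{Output}: $\hat X,\hat X'\in\cS$ in factored form;
\begin{itemize}
\item[1.] by the Lanczos method, find $\hat\lambda\in[\lambda_{\min}(H(u))-\mu,\ \lambda_{\min}(H(u))]$, with failure probability at most $(\beta/k)^2$; let $\tilde S=\pi((H(u)-\hat\lambda I)/(2\mu))$, where the polynomial $\pi$ is within $\beta/(10k\sqrt n)$ of $e^{-x}$ on $[0,G/\mu+1]$; define $\tilde S'$ from $u'$ in the same way;
\item[2.] draw independent $n\times k$ Gaussian matrices $\Omega_1,\Omega_2$, compute an orthonormal basis $Q$ of the range of $[\tilde S\Omega_1,\tilde S'\Omega_1]$, and set $Z=[\,Q,\ k^{-1/2}(I-QQ^T)\Omega_2\,]$;
\item[3.] \textbf{output} $\hat X=\tilde SZZ^T\tilde S/\|\tilde SZ\|_F^2$ and $\hat X'=\tilde S'ZZ^T\tilde S'/\|\tilde S'Z\|_F^2$.
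\end{itemize}
\algline

The matrices $\tilde S$ and $\tilde S'$ are only applied to vectors and are never formed. If a denominator vanishes, the corresponding output is $e_1e_1^T$.

We let $\SK(u,k)$ be the matrix $\hat X$ obtained with $u'=u$. To define $\DE(u,u',k)$, let $Y_i:=\cA(\hat X-\hat X')$ be obtained from an independent run with sample size $2^ik$. Draw $i\ge1$ with probability $\pi_i:=(2^{3/2}-1)2^{-3i/2}$, compute only $Y_0$, $Y_{i-1}$ and $Y_i$, and return
\begin{equation}\label{eq:DE}
\DE(u,u',k):=Y_0+(Y_i-Y_{i-1})/\pi_i .
\end{equation}

\begin{prop}\label{prop:est}
There is an absolute constant $c_0$ such that, with $\sigma:=c_0p$, the following statements hold for all $u,u'\in\cU$:
\begin{itemize}
\item[(a)] $\hat X=\SK(u,k)$ satisfies $\E\|\cA(\hat X-X(u))\|_p^2\le\sigma^2\Lambda^2/k^2$;
\item[(b)] for every fixed $B\succeq0$, it satisfies $\E\ip B{\hat X}\le c_0(\ip B{X(u)}+\beta\|B\|)$;
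\item[(c)] the error $\zeta:=\DE(u,u',k)-\cA(X(u)-X(u'))$ satisfies
\[
\E\zeta=0,\qquad \E\|\zeta\|_p^2\le\frac{\sigma^2\Lambda^2}{k^2}\big(h(u,u')^2+\beta^2\big);
\]
\item[(d)] in expectation, and up to powers of $\log(nk/\beta)$ and $\log(2+G/\mu)$, each subroutine uses $k\sqrt{1+G/\mu}$ products, $k$ evaluations, and $nk\sqrt{1+G/\mu}+mk+nk^{1.4}$ further operations.
\end{itemize}
\end{prop}

\subsection{Proof of Proposition~\ref{prop:est}}

For a random scalar or vector $\zeta$, write $|\zeta|_r:=(\E\|\zeta\|_p^r)^{1/r}$. We first analyze steps 2 and 3.

\begin{lem}\label{lem:sketch}
Let $S,S'$ be symmetric with unit Frobenius norm, and run steps 2 and 3 with nonzero multiples of them in place of $\tilde S,\tilde S'$. Then, for every $B\succeq0$,
\begin{gather*}
|\cA(\hat X-S^2)|_2\lesssim\frac{p\Lambda}k,\qquad \E\ip B{\hat X}\lesssim\ip B{S^2},\\
|\cA(\hat X-\hat X'-S^2+S'^2)|_2\lesssim\frac{p\Lambda}k\|S-S'\|_F .
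\end{gather*}
\end{lem}

\begin{proof}
The outputs do not depend on the multiples, so we take them to be one. Let $P:=I-QQ^T$, $R:=S-S'$, $W:=SZZ^TS$, $W':=S'ZZ^TS'$ and $t:=\tr W$.

\emph{Deflation.} Suppose that $\|SP\|>4/\sqrt k$. Then there is a unit vector $x$ with $\Omega_1^TSx=0$ and $\|Sx\|>4/\sqrt k$. Hence $\ker\Omega_1^T$ contains a unit vector of the ellipsoid $\{Sx':\|x'\|\le\sqrt k/4\}$. This ellipsoid has Gaussian width at most $\sqrt k\|S\|_F/4=\sqrt k/4$. By (F3), the event has probability at most $e^{-k/8}$. Since $\|SP\|\le1$ always, and the same argument applies to $S'$,
\begin{equation}\label{eq:defl}
\big|\,\|SP\|+\|S'P\|\,\big|_4\lesssim k^{-1/2}.
\end{equation}

\emph{Sampling.} Condition on $\Omega_1$. For symmetric $M$, the quantity $\ip M{ZZ^T-I}$ is a quadratic polynomial in $\Omega_2$ with mean zero and variance $2\|PMP\|_F^2/k$. Let $N:=W-W'-S^2+S'^2$. Then $\ip{A_i}N$ is this quantity for $M=SA_iS-S'A_iS'=RA_iS+S'A_iR$, and
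\[
\|PMP\|_F\le\|A_iR\|_F\,(\|SP\|+\|S'P\|).
\]
Apply (F4) with exponent $\max\{p,4\}$ to each coordinate, then Minkowski's inequality, Lemma~\ref{lem:basic}(a) and \eqref{eq:defl}. Repeat the computation with $I$ in place of the $A_i$, and with $M=SA_iS$ or $M=S^2$. This gives
\begin{equation}\label{eq:noise}
|\cA(N)|_4\lesssim\frac{p\Lambda\|R\|_F}k,\quad |\tr N|_4\lesssim\frac{\|R\|_F}k,\quad |\cA(W-S^2)|_4\lesssim\frac{p\Lambda}k,\quad |t-1|_4\lesssim\frac1k .
\end{equation}

\emph{Normalization.} Given $\Omega_1$, the variable $t=\|SQ\|_F^2+\|SP\Omega_2\|_F^2/k$ is a convex combination of $1$ and of variables with law $\chi_k^2/k$. Jensen's inequality and $k\ge16$ give $|1/t|_4\lesssim1$. The identities
\begin{gather*}
\hat X-S^2=t^{-1}\big[W-S^2+(1-t)S^2\big],\\
\hat X-\hat X'-S^2+S'^2=t^{-1}\big[N+(1-t)(S^2-S'^2)-(\tr N)\hat X'\big],
\end{gather*}
together with \eqref{eq:noise}, Lemma~\ref{lem:basic}(a)--(b) and the Cauchy--Schwarz inequality, prove the first and third bounds. Finally, given $\Omega_1$, the variable $\ip BW$ has mean $\ip B{S^2}$ and variance at most $2\ip B{S^2}^2$. Hence $\E\ip B{\hat X}\le|\ip BW|_2\,|1/t|_2\lesssim\ip B{S^2}$.
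\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:est}]
Suppose that the Lanczos runs succeed. Then $e^{-(H(u)-\hat\lambda I)/(2\mu)}$ has Frobenius norm at least $e^{-1/2}$, and is within $\beta/(10k)$ of $\tilde S$ in that norm. Hence $S:=\tilde S/\|\tilde S\|_F$ satisfies $\|S-X(u)^{1/2}\|_F\le\beta/k$, and likewise for $S'$. The runs fail with probability at most $2(\beta/k)^2$, and in that case the outputs still lie in $\cS$. Lemmas~\ref{lem:sketch} and \ref{lem:basic}(a)--(b) now give (a), (b) and
\[
|Y_i-\cA(X(u)-X(u'))|_2\lesssim2^{-i}p\Lambda\,(h(u,u')+\beta)/k .
\]
The mean of \eqref{eq:DE} telescopes to $\lim_i\E Y_i=\cA(X(u)-X(u'))$. Since $\sum_i4^{-i}/\pi_i<\infty$, part (c) follows.

By (F1) and (F2), the Lanczos runs and the polynomial need $\sqrt{1+G/\mu}$ products per vector, up to logarithmic factors. They are applied to $\mathcal O(k)$ vectors. Step 2 takes $\mathcal O(nk^{1.4})$ further operations by (F6). Part (d) follows because $\sum_i\pi_i2^{1.4i}i^r<\infty$ for every fixed $r$.
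\end{proof}

\section{Applications}\label{sec:apps}

This section applies Theorem~\ref{thm:upper} to the examples of Section~\ref{sec:intro}.

\subsection{Semidefinite Programming}

\begin{cor}\label{cor:sdp}
Let $\|A_i\|\le1$ for all $i$, and let $\eps\in(0,1]$. One can compute $\hat X\in\cS$, factored and of rank $\tO(1/\eps)$, and $\hat y$ in the unit simplex, such that
\[
\E\Big[\max_i\ip{A_i}{\hat X}-\lambda_{\min}\Big(\sum_i\hat y_iA_i\Big)\Big]\le\eps .
\]
In expectation, this takes $\tO(\eps^{-3/2})$ products, $\tO(1/\eps)$ evaluations, and $\tO((\mathrm{nnz}+n+m)\eps^{-3/2})$ arithmetic operations in total.
\end{cor}

\begin{proof}
Let $\nu=\eps/(2\log2m)$, $C=0$ and $g(v)=\nu\log\sum_ie^{v_i/\nu}$. Then (A1)--(A3) hold with $p=\max\{2,\log m\}$, $L=1/\nu$, $\Lambda=e$ and $G=1$. Apply Theorem~\ref{thm:upper} with tolerance $\eps/2$, and set $\hat y=\nabla g(\hat v)$. We have $g(v)\ge\max_iv_i$. Also, $g(\hat v)-\ip{\hat y}{\hat v}$ is $\nu$ times the entropy of $\hat y$, and so is at most $\eps/2$. This proves the accuracy bound. A product or an evaluation costs $\mathcal O(\mathrm{nnz}+n+m)$ operations, and $\bar\kappa=\tO(1/\eps)$.
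\end{proof}

\subsection{Matrix Completion with Spectral Regularizers}

Let $b$ list the observed entries of an $n_1\times n_2$ matrix on an index set $\mathcal I$, with at most $\Delta$ entries in any row or column. Consider
\begin{equation}\label{eq:mc}
\min_{\|U\|_*\le R}\Big\{\Phi(U):=\frac12\sum_{(i,j)\in\mathcal I}(U_{ij}-b_{ij})^2+f_2(U)+\lambda\|U\|_*\Big\},
\end{equation}
where $\lambda\ge0$ and $f_2$ is a differentiable, concave, absolutely symmetric function of the singular values with $\|\nabla f_2\|\le\gamma$. This has the three-term structure studied in \cite{KM}.

Let $\Phi_U$ denote $\Phi$ with $f_2$ linearized at $U$. The quantity $\Phi(U)-\min\Phi_U$, with the minimum taken over the ball, is nonnegative and vanishes exactly at the stationary points of \eqref{eq:mc}. Put $G:=R(R+\|b\|+\lambda+\gamma)$ and $\cN_\eps:=(1+R\sqrt{\Delta/\eps})\sqrt{G/\eps}$, where $\eps\le G$.

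\begin{cor}\label{cor:mc}
With probability at least $2/3$:
\begin{itemize}
\item[(a)] if $f_2=0$, then $\tO(\cN_\eps)$ products give an $\eps$-optimal solution of \eqref{eq:mc};
\item[(b)] in general, $\tO([1+(\Phi(0)-\min\Phi)/\eps]\,\cN_\eps)$ products give $U$ with $\Phi(U)-\min\Phi_U\le\eps$.
\end{itemize}
The only singular value decompositions needed are thin ones, of factored iterates of rank $\tO(1+R\sqrt{\Delta/\eps})$.
\end{cor}

\begin{proof}
Let $X\in\cS$ have diagonal blocks of orders $n_1,n_2,1$, and put $U'=2RX_{12}$. Then $\|U'\|_*\le R(\tr X_{11}+\tr X_{22})$, and every $U'$ in the ball arises with equality. Thus minimizing $\Phi_U$ is an instance of \eqref{eq:P}, up to an additive constant. In this instance $\|C\|\le R(\lambda+\gamma)$, $A_{ij}=R(e_ie_{n_1+j}^T+e_{n_1+j}e_i^T)$, and
\[
g(v)=\max_{\|y\|\le R+\|b\|}\{\ip y{v-b}-\|y\|^2/2\},
\]
which equals $\|v-b\|^2/2$ on $\cA(\cS)$. The assumptions hold with $p=2$, $L=1$, $\Lambda=R\sqrt\Delta$ and the stated $G$. This proves (a).

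For (b), start from $U=0$ and compute $U'$ with $\Phi_U(U')\le\min\Phi_U+\eps/2$. Stop if $\Phi(U)-\Phi_U(U')\le\eps/2$, in which case $U$ has the required property. Otherwise, concavity gives $\Phi(U')\le\Phi_U(U')<\Phi(U)-\eps/2$, and we continue from $U'$. Independent repetitions make the $i$th call fail with probability at most $1/(10i^2)$. The gradient $\nabla f_2(U)$ is read off from a thin decomposition of $U$, since a differentiable even function has zero derivative at zero.
\end{proof}

The Frank--Wolfe bound for (a) is $\tO(R^2G^{1/2}\eps^{-3/2})$. Up to logarithmic factors, the new bound is smaller when $\eps<R^2/\Delta$.

\section{AEG Iteration Complexities}\label{sec:upper}

This section proves Theorem~\ref{thm:upper}. Let $\Psi(u,v):=F(u)+g(v)$ and $D:=D_\Psi$, and define
\[
\varrho(z,z')^2:=\mu h(z,z')^2+\|y(z)-y(z')\|_q^2/(2L).
\]
By Lemma~\ref{lem:basic}(c)--(d), $\varrho^2\le D$. Let $\xi_\ell:=b^\ell-\cA(X(z^\ell))$ be the error carried into the $\ell$th static call, and put
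\[
z^*=(u^*,v^*):=z^*(\xi_K),\qquad E(z):=D(z,z^*),\qquad e_\ell:=\E\,E(z^\ell),\qquad \tau:=\eta T .
\]
The function $E$ is convex and nonnegative, and $\tau\ge16(J+3)\ge48$.

The point $z^*$ depends on the \emph{final} error $\xi_K$, and hence on the future of every iteration. It therefore enters only inequalities that hold on every sample path, and never a term that we claim has mean zero. All expectations below are finite, because the estimates are square integrable and $\nabla g$ is Lipschitz continuous.

\subsection{Static AEG Iteration Complexity}

Fix the call that starts from $z_0=z^\ell$. Let $a_j^t$ be the anchors used in iteration $t$, and let $y_t:=y(w_t)$. Let $\zeta_j^t$ be the error of the estimate $\delta_j$ in use at iteration $t$, and let $\zeta^t$ be the error of the estimate $\delta$ in step 2. Telescoping gives
\begin{equation}\label{eq:err}
b_t+\delta=\cA(X(w_t))+\xi_K+r_t,\qquad r_t:=(\xi_\ell-\xi_K)+\zeta^t+\sum_{j<J}\zeta_j^t .
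\end{equation}
The total movement and the total noise of the call are
\[
\cM:=\sum_{t<T}\sum_{j\le J}2^{-j}\varrho(a_j^t,w_t)^2,\qquad \cN:=L\eta^2\sum_{t<T}\Big(\|\zeta^t\|_p^2+\sum_{j<J}2^j\|\zeta_j^t\|_p^2\Big).
\]
The first lemma shows that the anchors control the movement at every scale, at the price of a factor $J+1$.

\begin{lem}\label{lem:path}
On every sample path,
\[
\tau E(z^{\ell+1})+\cM\le(J+1)E(z_0)+\alpha\sum_{t<T}D(z_{t+1},w_t)+\eta\sum_{t<T}\ip{y_t-u^*}{r_t}.
\]
\end{lem}

\begin{proof}
Let $\Gamma_t:=(y_t,b_t+\delta)$ and $P_t:=\nabla\Psi(w_t)-\nabla\Psi(z^*)$. Step 2 gives
\begin{equation}\label{eq:step}
\alpha(z_{t+1}-w_t)=\eta(\Gamma_t-z^*)+\eta(z^*-w_t)+\sum_j2^{-j}(a_j^t-w_t).
\end{equation}
For every $a$, we have $\ip{P_t}{a-w_t}=E(a)-E(w_t)-D(a,w_t)$. In particular, $\ip{P_t}{z^*-w_t}\le-E(w_t)$. With $d_t:=\cA(X(w_t)-X(u^*))$, relations \eqref{eq:fixed} and \eqref{eq:err} give
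\[
P_t=(-d_t,\ y_t-u^*),\qquad \Gamma_t-z^*=(y_t-u^*,\ d_t+r_t).
\]
Hence $\ip{P_t}{\Gamma_t-z^*}=\ip{y_t-u^*}{r_t}$. Take the inner product of \eqref{eq:step} with $P_t$. The terms $E(w_t)$ cancel by the definition of $\alpha$, and we obtain
\begin{multline*}
\eta E(z_{t+1})+\sum_j2^{-j}D(a_j^t,w_t)\\
\le\sum_j2^{-j}\big[E(a_j^t)-E(z_{t+1})\big]+\alpha D(z_{t+1},w_t)+\eta\ip{y_t-u^*}{r_t}.
\end{multline*}
Now sum over $t$. The anchor of level $j$ is constant on blocks of $2^j$ iterations, and the next anchor is the mean of the points $z_{t+1}$ over the block. By convexity of $E$, a block contributes at most $E(\text{anchor})-E(\text{next anchor})$ to the first sum on the right. So each level contributes at most $E(z_0)$ in total. Convexity also gives $TE(z^{\ell+1})\le\sum_tE(z_{t+1})$.
\end{proof}

The next lemma shows that the movement pays for the noise.

\begin{lem}\label{lem:noise}
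We have
\[
\E\cN\le\frac{7\,\E\cM+3T\mu\beta^2}{100p},\qquad \alpha\,\E\sum_{t<T}D(z_{t+1},w_t)\le\frac{\E\cM+T\mu\beta^2}5 .
\]
\end{lem}

\begin{proof}
Note that $L\eta^2\Lambda^2=\mu/25$ and $\sigma^2/k^2\le1/(4p)$. The estimate $\delta_j$ has sample size $2^jk$, so Proposition~\ref{prop:est}(c) gives
\[
\E\cN\le\frac1{100p}\,\E\sum_t\Big[\mu h(w_t,z_t)^2+\sum_{j<J}2^{-j}\mu h(a_j^t,a_{j+1}^t)^2+3\mu\beta^2\Big].
\]
The first bound follows from $z_t=a_0^t$ and $\mu h(a_j^t,a_{j+1}^t)^2\le2\varrho(a_j^t,w_t)^2+2\varrho(a_{j+1}^t,w_t)^2$.

Next, $z_{t+1}-w_t=(\eta/\alpha)(y_t-y(z_t),\delta)$ and $\alpha\ge1$. By Lemma~\ref{lem:basic}(c)--(d),
\[
\alpha D(z_{t+1},w_t)\le\frac{\eta^2}2\Big[\frac{\Lambda^2}\mu\|y_t-y(z_t)\|_q^2+L\|\delta\|_p^2\Big].
\]
Lemma~\ref{lem:basic}(a)--(b) and Proposition~\ref{prop:est}(c) give $\E\|\delta\|_p^2\le10\Lambda^2\,\E[h(w_t,z_t)^2+\beta^2]$. The right-hand side above therefore has mean at most $5\eta^2\kappa^2\,\E[\varrho(z_t,w_t)^2+\mu\beta^2]$, and $5\eta^2\kappa^2=1/5$.
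\end{proof}

\begin{prop}\label{prop:epoch}
For $0\le\ell<K$,
\[
e_{\ell+1}\le\frac{e_\ell}{16}+3L\tau\,\E\|\xi_K-\xi_\ell\|_p^2+5\kappa\mu\beta^2 .
\]
\end{prop}

\begin{proof}
Let $\Sigma:=\sum_t(\zeta^t+\sum_j\zeta_j^t)$. The last sum in Lemma~\ref{lem:path} equals $\mathrm{I}+\mathrm{II}+\mathrm{III}+\mathrm{IV}$, where
\begin{align*}
\mathrm{I}&=\eta\sum_t\Big[\ip{y_t-y(z_0)}{\zeta^t}+\sum_j\ip{y(a_j^t)-y(z_0)}{\zeta_j^t}\Big],&
\mathrm{II}&=\eta\sum_{t,j}\ip{y_t-y(a_j^t)}{\zeta_j^t},\\
\mathrm{III}&=\eta\ip{y(z_0)-u^*}{\Sigma},&
\mathrm{IV}&=\eta\sum_t\ip{y_t-u^*}{\xi_\ell-\xi_K}.
\end{align*}
In each inner product of $\mathrm{I}$, the first factor is determined before the second is drawn. Hence $\E\,\mathrm{I}=0$.

For the other terms, we use $\|y(z)-y(z')\|_q\le\sqrt{2L}\,\varrho(z,z')$, $u^*=y(z^*)$ and Young's inequality. This gives
\[
\mathrm{II}\le\frac{\cM}5+\frac52\cN,\qquad \mathrm{III}\le E(z_0)+\frac{L\eta^2}2\|\Sigma\|_p^2 .
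\]
Order the calls to $\DE$ in time. Then $\Sigma$ is a sum of martingale differences in which each error of level $j$ has weight $2^j$. By (F5), $L\eta^2\,\E\|\Sigma\|_p^2\le(p-1)\E\cN$.

Since $a_J^t=z_0$, the Cauchy--Schwarz inequality gives $\sum_t\varrho(w_t,z_0)\le T\sqrt{\cM}$. Therefore
\[
\mathrm{IV}\le\tau\sqrt{2L}\,\|\xi_K-\xi_\ell\|_p\Big(\sqrt{\cM}+\sqrt{E(z_0)}\Big)\le\frac{\cM}5+E(z_0)+3L\tau^2\|\xi_K-\xi_\ell\|_p^2 .
\]
Insert these bounds into Lemma~\ref{lem:path} and take expectations. The coefficient of $\E\cN$ is $(p+4)/2\le3p/2$. By Lemma~\ref{lem:noise}, the coefficient of $\E\cM$ on the right is then at most $3/5+21/200<1$. We conclude that
\[
\tau e_{\ell+1}\le(J+3)e_\ell+3L\tau^2\,\E\|\xi_K-\xi_\ell\|_p^2+T\mu\beta^2 .
\]
Dividing by $\tau$ finishes the proof.
\end{proof}

\subsection{Dynamic AEG Iteration Complexity}

\begin{prop}\label{prop:final}
We have $L\,\E\|\xi_K\|_p^2\le\mu$ and $\E\,h(z^K,z^*)\le2\Theta^{-2}$.
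\end{prop}

\begin{proof}
The increments $\xi_{i+1}-\xi_i$ are martingale differences, and $pL\sigma^2\Lambda^2/\bar k^2\le\mu/(100\tau^2K^2)$. By (F5) and Proposition~\ref{prop:est}(c),
\begin{equation}\label{eq:drift}
L\,\E\|\xi_K-\xi_\ell\|_p^2\le\frac{\mu}{100\tau^2K^2}\sum_{i=\ell}^{K-1}\E\big[h(z^{i+1},z^i)^2+\beta^2\big].
\end{equation}
With $h^2\le2$, and with Proposition~\ref{prop:est}(a) applied to $\xi_0$, this proves the first claim.

Next, $\mu h(z^{i+1},z^i)^2\le2E(z^i)+2E(z^{i+1})$. Proposition~\ref{prop:epoch}, \eqref{eq:drift} and $\tau\ge48$ therefore give
\[
e_{\ell+1}\le\frac{e_\ell}{16}+\frac1{400}\sum_{i=\ell}^Ke_i+6\kappa\mu\beta^2\qquad(0\le\ell<K).
\]
Let $\bar e:=\max_{\ell\le K}2^\ell e_\ell$. Multiplying by $2^{\ell+1}$ yields $2^{\ell+1}e_{\ell+1}\le\bar e/2+2^K\cdot6\kappa\mu\beta^2$. Hence
\[
e_K\le2^{-K}\bar e\le\max\{2^{-K}e_0,\ 12\kappa\mu\beta^2\}.
\]
It remains to bound $e_0$. For $u,u'\in\cU$, we have $D_F(u,u')\le2\|H(u)-H(u')\|\le4G$. Also, $D_g(0,v^*)\le L\Lambda^2+L\|\xi_K\|_p^2$. Thus $e_0\le4G+\mu\kappa^2+\mu\le\mu\Theta^2$. By \eqref{eq:params} and $\Theta\ge3$, we get $e_K\le4\mu\Theta^{-4}$. The second claim follows from $\mu h(z^K,z^*)^2\le E(z^K)$.
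\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
(a) Let $h_*:=h(z^K,z^*)$, $\hat y:=\nabla g(\hat v)$ and $B:=H(\hat y)-\lambda_{\min}(H(\hat y))I$, so that $0\preceq B\preceq2GI$. Since $\hat v-v^*=\cA(X(z^K)-X(u^*))$, Lemma~\ref{lem:basic}(a)--(b) and (A1) give
\[
\|H(\hat y)-H(u^*)\|\le\Lambda L\|\hat v-v^*\|_p\le2\mu\kappa^2h_* .
\]
By Lemma~\ref{lem:basic}(b) and (e),
\[
\ip B{X(z^K)}\le\mu\log n+4\mu\kappa^2h_*+4Gh_*\le\mu\log n+4\mu\Theta^2h_* .
\]
The matrix $B$ is determined before the last sketch is drawn. Propositions~\ref{prop:est}(b) and \ref{prop:final} thus give $\E\ip B{\hat X}\lesssim\mu\log2n$. Moreover, by Propositions~\ref{prop:est}(a) and \ref{prop:final},
\[
\E\,D_g(\cA(\hat X),\hat v)\le L\,\E\|\cA(\hat X-X(z^K))\|_p^2+L\,\E\|\xi_K\|_p^2\le2\mu .
\]
By \eqref{eq:gap}, the expected gap is $\lesssim\mu\log2n$. This is at most $\eps$ when $c_1$ is large. The factor of $\hat X$ has at most $3\bar k=\tO(\bar\kappa)$ columns.

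(b)--(c) We have $T=\tO(\bar\kappa)$, and $J$, $K$ and $k$ are $\tO(1)$. The sample sizes of all calls to $\SK$ and $\DE$ add up to $K(J+1)kT+(K+2)\bar k=\tO(\bar\kappa)$. Each iteration also uses two gradients of $g$ and $\mathcal O(Jm)$ operations. Now apply Proposition~\ref{prop:est}(d).
\end{proof}

\section{Lower Iteration Complexities}\label{sec:lower}

This section proves Theorem~\ref{thm:lower}. Its notation is independent of the parameters in \eqref{eq:params}. The hard instances force an algorithm to solve $k$ linear systems with the same matrix, of condition number about $1/\theta$. We first show that this takes order $k/\theta$ multiplications.

\subsection{A Direct-Sum Bound}

Fix an integer $k\ge1$ and $0<\theta\le1/60$. Let $r:=1-\theta$ and $d:=\lceil(100k/\theta)^8\rceil$. Let $W,W'\in\R^{d\times k}$ consist of the first $k$ and the next $k$ coordinate vectors. Draw $U$ uniformly among the matrices that vanish on the range of $W'$ and map its orthogonal complement isometrically onto the orthogonal complement of the range of $W$.

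Let $n:=k+d+1$. Split $x\in\R^n$ as $(x_0,x_1,x_2)\in\R^k\times\R^d\times\R$, and let $X_0$ be the leading $k\times k$ block of $X$. Define
\[
Bx:=(I-rU)x_1-\sqrt\theta\,Wx_0,\qquad\text{so that}\quad\|B\|\le3 .
\]
Suppose that $V$ is a partial isometry with $W^TV=0$, and let $z=(I-rV)^{-1}Wx_0$. Then $z=Wx_0+rVz$ is an orthogonal sum, and hence
\begin{equation}\label{eq:bal}
\|x_0\|^2=(1-r^2)\|z\|^2+r^2\|(I-V^TV)z\|^2,\qquad\theta\le1-r^2\le2\theta .
\end{equation}

\begin{lem}\label{lem:direct}
The following statements hold:
\begin{itemize}
\item[(a)] for every $U$, some $X\in\cS$ satisfies $X_0=I/(2k)$ and $\ip{B^TB}X=0$;
\item[(b)] an algorithm that makes $N\le k/(20\theta)$ multiplications by $U$ or $U^T$ has probability at most $1/10$ of returning $X\in\cS$ with
\begin{equation}\label{eq:succ}
\|X_0-I/(2k)\|_*\le1/50\qquad\text{and}\qquad\ip{B^TB}X\le\theta^2/20 .
\end{equation}
\end{itemize}
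\end{lem}

\begin{proof}
(a) For $a\le k$, the vector $x^a=(e_a,\sqrt\theta(I-rU)^{-1}We_a,0)$ lies in $\ker B$, and $\|x^a\|^2\le2$ by \eqref{eq:bal}. Take $(2k)^{-1}\sum_ax^a(x^a)^T$ and add a multiple of $e_ne_n^T$ to make the trace one.

(b) Fix the random seed of the algorithm. We may assume that no query is redundant. After $t$ queries, the algorithm knows a partial isometry $U_t$ of rank $t$, which is the restriction of $U$ to a subspace, with $U_0=0$. By orthogonal invariance, $U-U_t$ is conditionally a uniform isometry between the two unexplored subspaces, which have dimension $d-k-t\ge d/2$. Thus $U_{t+1}=U_t+ye^T$ for unit vectors $y$ and $e$. One of them is determined by the past, and the other is uniform on the sphere of an unexplored subspace.

\emph{Step 1: the resolvent changes slowly.} Let $R_t:=(I-rU_t)^{-1}$, so that $\|R_t\|\le1/\theta$. The resolvent identity gives
\[
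R_{t+1}-R_t=r(1+re^TR_{t+1}y)\,R_tye^TR_t .
\]
For any fixed matrix $M$, it follows that $|\tr M(R_{t+1}-R_t)|\le(2/\theta)|e^TR_tMR_ty|$. Taking expectations and summing,
\[
\E|\tr M(R_N-I)|\le3N\theta^{-3}\|M\|/\sqrt d .
\]
Write $V:=U_N$ and $R:=R_N$. We apply this bound to $M=I$, and to the $k^2$ rank-one matrices that select the entries of $W'^TRW$.

Let $\Pi:=I-V^TV-W'W'^T$ be the projector onto the unexplored domain, and let
\[
\rho(x):=(I-rV)x_1-\sqrt\theta\,Wx_0,\qquad\mathcal E(x):=\|\rho(x)\|^2+r^2\|\Pi x_1\|^2 .
\]
Then $\|Bx\|^2=\mathcal E(x)-2r\rho(x)^T(U-V)x_1$. Write the output as a finite sum $X=\sum xx^T$, determined by the answers, and let $\mathcal E(X):=\sum\mathcal E(x)$. Since $\|\sum\rho(x)x_1^T\|_F\le3$, the difference $\ip{B^TB}X-\mathcal E(X)$ has second moment at most $72/d$.

By Markov's inequality and the choice of $d$, with probability at least $9/10$,
\begin{equation}\label{eq:good}
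\tr R\le d+1,\qquad\|W'^TRW\|\le0.1,\qquad\ip{B^TB}X\ge\mathcal E(X)-0.03\,\theta^2 .
\end{equation}
We show that \eqref{eq:good} and \eqref{eq:succ} cannot both hold.

\emph{Step 2: each query adds about one unit of trace.} Expanding $rV=I-R^{-1}$ gives
\begin{equation}\label{eq:poisson}
R(I-r^2VV^T)R^T=R^T(I-r^2V^TV)R=R+R^T-I .
\end{equation}
Let $\Pi':=I-VV^T-WW^T$, a projector of rank $d-N-k$. We have $I-r^2VV^T\succeq WW^T+\Pi'$. Also $\Pi'R=\Pi'$, so $\|R\Pi'\|_F^2\ge\|\Pi'R\Pi'\|_F^2=d-N-k$. Taking traces in \eqref{eq:poisson}, we find that $M_0:=W^TR^TRW$ satisfies
\[
\tr M_0\le2\tr R-d-(d-N-k)\le N+k+2 .
\]
Moreover, $\|M_0\|\le1/\theta$ by \eqref{eq:bal}.

\emph{Step 3: a small trace forces a large residual.} Since $I-r^2V^TV\succeq\Pi$, identity \eqref{eq:poisson} gives $\|\Pi R\|^2\le2/\theta$. For $z=RWx_0$, we have $\sqrt\theta\,z=x_1-R\rho(x)$. Therefore
\[
r^2\|\Pi z\|^2\le\frac{2r^2}\theta\|\Pi x_1\|^2+\frac4{\theta^2}\|\rho(x)\|^2\le\frac4{\theta^2}\mathcal E(x).
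\]
By \eqref{eq:bal} and \eqref{eq:good}, $0.99\|x_0\|^2\le2\theta\,x_0^TM_0x_0+4\theta^{-2}\mathcal E(x)$. Sum this over the terms of $X$ and use the first condition in \eqref{eq:succ} to get
\[
0.99\cdot0.48\le\frac{\theta(N+k+2)}k+\frac2{50}+\frac4{\theta^2}\mathcal E(X)\le0.14+\frac4{\theta^2}\mathcal E(X).
\]
Hence $\mathcal E(X)>0.08\,\theta^2$. By \eqref{eq:good}, $\ip{B^TB}X>\theta^2/20$, which contradicts \eqref{eq:succ}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

Let $k$ be a power of two. Consider the $k^2$ Kronecker products, of order $k$, of the matrices
\[
\begin{pmatrix}1&0\\0&1\end{pmatrix},\quad\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
They are orthogonal matrices, they are pairwise orthogonal in the trace inner product, and each is symmetric or skew-symmetric. The symmetric ones, denoted by $P_a$ with $P_0=I$, form an orthogonal basis of the symmetric matrices, and $\|P_a\|_F^2=k$. Let $\hat P_a$ be $P_a$ padded with zeros to order $n$.

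One multiplication by $B^TB$ takes one multiplication by $U$ and one by $U^T$. By Lemma~\ref{lem:direct}(b), it is enough to build instances in which only a multiple of $B^TB$ is hidden and every $\eps$-optimal $X$ satisfies \eqref{eq:succ}. An algorithm then needs more than $k/(40\theta)$ multiplications in the worst case.

\medskip
(a) Choose $k$ with $1/(100\eps)<k\le1/(50\eps)$, and let $\theta=\sqrt{180\eps}$. Let $A_1=B^TB/9$, and let the other matrices be $\pm(\hat P_0-I/2)$ and $\pm\hat P_a$ for $a\ne0$. All have norm at most one. The optimal value is zero by Lemma~\ref{lem:direct}(a).

If $X$ is $\eps$-optimal, then $\ip{B^TB}X\le9\eps=\theta^2/20$, and $|\ip{P_a}{X_0-I/(2k)}|\le\eps$ for all $a$. Consequently,
\[
\|X_0-I/(2k)\|_*^2\le k\|X_0-I/(2k)\|_F^2=\sum_a\ip{P_a}{X_0-I/(2k)}^2\le k^2\eps^2\le50^{-2}.
\]
Thus \eqref{eq:succ} holds, and $k/\theta$ is of order $\eps^{-3/2}$.

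\medskip
(b) By rescaling $\cA$ and $g$, we may assume that $\Lambda=1$. Let $k$ be the largest power of two not exceeding $\sqrt{L/\eps}/100$, and let $\theta=\sqrt{360\eps/G}$. Put $C=GB^TB/18$ and $A_a=\hat P_a/k$. Then $\|\sum_aA_a^2\|\le1$, so (A2) holds. Let $b_0=1/(2k)$ and $b_a=0$ for $a\ne0$, and define
\[
g(v):=\max\big\{\ip y{v-b}-\|y\|^2/(2L):\ \|\cA^*y\|\le100\eps\big\}.
\]
Then (A1) holds, and (A3) holds because $\|C\|+100\eps\le G$. We have $g\ge0$ and $g(b)=0$, so $\phi_*=0$ by Lemma~\ref{lem:direct}(a).

The matrix $\cA^*y$ ranges over all symmetric matrices supported on the leading block. On the feasible set of the maximum, $\|y\|^2=k\|\cA^*y\|_F^2\le(100k\eps)^2\le L\eps$. By the duality of the operator and nuclear norms,
\[
g(\cA(X))\ge100\eps\,\|X_0-I/(2k)\|_*-\eps/2 .
\]
Hence $\phi(X)\le\eps$ implies that $\|X_0-I/(2k)\|_*\le1/50$ and $\ip{B^TB}X\le18\eps/G=\theta^2/20$. Thus \eqref{eq:succ} holds, and $k/\theta$ is of order $\sqrt{LG}/\eps$. \qed

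\appendix
\section{Technical Bounds}\label{app:tools}

The following published results are used in Sections~\ref{sec:sketch} and \ref{sec:upper}.
\begin{itemize}
\item[(F1)] If $H$ is symmetric of order $n$ and $\|H\|\le G$, then $\mathcal O(\sqrt{1+G/\mu}\,\log(2n/\nu))$ Lanczos steps from a random start determine $\lambda_{\min}(H)$ within $\mu/2$, with probability at least $1-\nu$ \cite{KW}.
\item[(F2)] For $s\ge1$ and $\nu\in(0,1/2]$, there is an explicit polynomial of degree $\mathcal O(\sqrt s\,\log(1/\nu))$ that is within $\nu$ of $e^{-x}$ on $[0,s]$ \cite[Theorem 4.1]{SV}.
\item[(F3)] Let $\mathcal T$ be a closed subset of the unit sphere of $\R^n$ with Gaussian width $w:=\E\max_{y\in\mathcal T}\ip\gamma y<k/\sqrt{k+1}$, where $\gamma\sim N(0,I)$. The kernel of a $k\times n$ Gaussian matrix meets $\mathcal T$ with probability at most $\exp(-(k/\sqrt{k+1}-w)^2/2)$. This is Gordon's inequality \cite{Gor} combined with Gaussian concentration.
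\item[(F4)] A polynomial $f$ of degree at most two in Gaussian variables satisfies $(\E|f|^r)^{1/r}\le(r-1)(\E f^2)^{1/2}$ for $r\ge2$ \cite[Theorem 5.10]{Jan}.
\item[(F5)] For $p\ge2$, we have $\|x+y\|_p^2\le\|x\|_p^2+\ip{\nabla\|x\|_p^2}y+(p-1)\|y\|_p^2$ \cite{DGVW}. Hence square integrable martingale differences satisfy $\E\|\sum_i\zeta_i\|_p^2\le(p-1)\sum_i\E\|\zeta_i\|_p^2$.
\item[(F6)] Since the exponent of matrix multiplication is below $2.4$ \cite{CW}, an $n\times k$ matrix can be orthogonalized, and projected onto the range of another such matrix, in $\mathcal O(nk^{1.4})$ operations; see \cite{DDH}.
\end{itemize}

\end{document}
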